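\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\DD}{{\mathcal{D}}}
\newcommand{\QQ}{{\mathcal{Q}}}
\renewcommand{\div}{\mathop{{\rm div}}}
\newcommand{\tr}{\mathop{{\rm tr}}}

\begin{document}

\title{Harmonic measure in the Loewner-Nirenberg problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be any domain of the $n$-sphere, $n\geq 3$, in which the
Loewner-Nirenberg equation has a positive solution. The maximal solution
defines a M\"obius-invariant metric on $\Omega$, and hence a harmonic measure
on $\pa\Omega$. We show that this measure is always carried by a set of
$\sigma$-finite $(n-1)$-dimensional Hausdorff measure. This is the
$n$-dimensional form of the planar upper bound of Makarov, Jones and Wolff,
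which is known to fail for Euclidean harmonic measure when $n\geq3$. The proof
rests on a pointwise differential inequality for the renormalized Green function.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}
Let $n\geq 3$. In a smooth bounded domain $\Omega$, the equation
\begin{equation}\label{eq:LN}
-\Delta u+n(n-2)u^{\frac{n+2}{n-2}}=0
\end{equation}
has a maximal solution $u_\Omega$, which tends to infinity on $\pa\Omega$
\cite{LN}. The hyperbolic radius $v_\Omega=u_\Omega^{-2/(n-2)}$ defines the metric
\[ g_\Omega=4v_\Omega^{-2}|dx|^2, \]
of scalar curvature $-n(n-1)$. This metric is natural under M\"obius
transformations, and decreases when $\Omega$ increases.

Now let $\Omega$ be an arbitrary proper subdomain of
$S^n=\RR^n\cup\{\infty\}$, and let $(\Omega_j)$ be an exhaustion of $\Omega$ by
smooth relatively compact domains. By Harnack's inequality, the decreasing limit
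$g_\Omega$ of the $g_{\Omega_j}$ is either zero or a smooth metric. In the
second case we call $\Omega$ \emph{hyperbolic}, and $g_\Omega$ again corresponds
to the maximal solution of (\ref{eq:LN}). Every bounded domain of $\RR^n$ is
hyperbolic.

For $x\in\Omega$, the harmonic measures of the $\Omega_j$ at $x$, for the
Laplace-Beltrami operator of $g_\Omega$, converge weakly to a probability
measure $\omega^x$ on $\pa\Omega$ (Lemma \ref{lem:omega}). We call it the
\emph{hyperbolic harmonic measure}.

\begin{theorem}\label{th:main}
Let $\Omega\subset S^n$, $n\geq3$, be any hyperbolic domain, and let $x\in\Omega$.
Then
\[ \limsup_{r\to0}\frac{\omega^x(B(\xi,r))}{r^{n-1}}>0
\quad\text{for $\omega^x$-almost every }\xi .\]
In particular, $\omega^x$ is carried by a Borel set of $\sigma$-finite
$(n-1)$-dimensional Hausdorff measure.
\end{theorem}

No regularity, thickness or connectedness of $\pa\Omega$ is assumed, and
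$g_\Omega$ need not be complete. The result is optimal, since $\omega^x$ is
equivalent to surface measure when $\pa\Omega$ is smooth.

After a M\"obius transformation, we may and do assume that
\[ x=\infty,\qquad K:=S^n\setminus\Omega\subset B_1,\]
where $B_r=B(0,r)$. We write $\omega=\omega^\infty$, and denote by $d$ the
distance to $\pa\Omega$. For smooth domains, the proof gives an inequality
which does not depend on the geometry of the boundary.

\begin{theorem}\label{th:smooth}
There is an $\ep=\ep(n)>0$ such that, if $\pa\Omega$ is smooth,
\[ \int_{\pa\Omega}\Big(\frac{d\omega}{dS}\Big)^{1-\ep}dS\leq C, \]
where $C$ depends only on $n$ and on a positive lower bound for
$\lim_{x\to\infty}|x|^{n-2}u_\Omega(x)$.
\end{theorem}

If the boundary is uniformly non-flat, the dimension drops. For
$\xi\in\pa\Omega$, say that $B(\xi,r)$ is \emph{$\delta$-flat} if, for some unit
vector $e$, the points of this ball with $(x-\xi)\cdot e>\delta r$ lie in
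$\Omega$, and those with $(x-\xi)\cdot e=0$ lie within $\delta r$ of $\pa\Omega$.

\begin{theorem}\label{th:drop}
Assume that $v_\Omega/d$ is bounded near $\pa\Omega$, and that for some
$\delta>0$ no ball $B(\xi,r)$ with $r<\delta$ is $\delta$-flat. Then $\omega$ is
carried by a set of Hausdorff dimension strictly less than $n-1$.
\end{theorem}

The first hypothesis holds, for instance, if $K\cap B(\xi,r)$ contains a ball of
radius $cr$ for all $\xi\in\pa\Omega$ and all small $r$.

\subsection{Motivation}
The metric $g_\Omega$ was introduced as a substitute for the Poincar\'e metric,
and one would like to know how much of the boundary theory of plane domains
it carries with it. In the plane, the Laplacian of the Poincar\'e metric is a
multiple of $\Delta$, so that hyperbolic and Euclidean harmonic measure
coincide. The central fact about this measure is that it lives on a set of
$\sigma$-finite length, however large the boundary may be.

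For $n\geq3$ the two measures differ, and the Euclidean one loses this property.
Theorem \ref{th:main} shows that the hyperbolic one keeps it. Theorems
\ref{th:smooth} and \ref{th:drop} go beyond the planar theory: both are false
for $n=2$, even for simply connected domains (see \cite{Mak} and
\cite[Ch.~VIII]{GM}).

\subsection{Earlier results}
Kichenassamy \cite{Ki} proved that if $\pa\Omega$ is of class $C^{2+\alpha}$,
then $v_\Omega$ is of class $C^{2+\alpha}$ up to the boundary, with
$v_\Omega=2d+O(d^2)$. This is our starting point. Expansions to all orders for
smooth boundaries are in \cite{ACF,Maz}, and singular boundary points with
tangent cones are treated in \cite{HS,HJS}. For arbitrary domains, Labutin
\cite{La} characterized the existence of a complete conformal metric of
constant negative scalar curvature by a Wiener test. The idea of studying a
solution of $\Delta u=u^\gamma$ through the linear operator
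$\Delta-u^{\gamma-1}$ is used by Marcus \cite{Mar} and by Ancona and Marcus
\cite{AM}. We know of no earlier result on the dimension of $\omega$ for
general domains.

In the plane, Makarov \cite{Mak} proved that harmonic measure of a simply
connected domain has dimension one. For arbitrary domains, Jones and Wolff
\cite{JW} proved that the dimension is at most one, as conjectured by
\O ksendal, and Wolff \cite{W1} obtained $\sigma$-finite length. For $n\geq3$,
Bourgain \cite{Bo} showed that Euclidean harmonic measure has dimension less
than $n$, but the snowflakes of Wolff \cite{W2} (see \cite{LVV} for $n>3$) show
that the dimension may exceed $n-1$.

The closest positive results in space concern a nonlinear equation. Lewis,
Nystr\"om and Vogel \cite{LNV}, and Akman, Lewis and Vogel \cite{ALV}, proved
$\sigma$-finiteness for the measures associated with $p$-harmonic functions,
$p\geq n$. As in these papers and in \cite{JW}, we look for an inequality with
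a favorable sign involving the density of the Green flux. The inequality
itself, and the passage to general domains, are different here. The search for
a vector field with nonnegative divergence follows the tradition of Obata
\cite{Ob} and of Gidas and Spruck \cite{GS}.

\subsection{Method of proof}
We use throughout the notation
\[ p=\frac{n-2}2,\quad q=\frac n2,\quad v=\frac{v_\Omega}2,\quad u=v^{-p},
\quad V=\frac{pq}{v^{2}},\quad g=g_\Omega .\]
Thus $q=p+1$ and $p+q=n-1$, and
\begin{equation}\label{eq:v}
v\Delta v=q(|\nabla v|^2-1),\qquad \Delta u=Vu,\qquad
\Delta_g=v^2\Delta-(n-2)v\nabla v\cdot\nabla .
\end{equation}
Let $H$ be the least positive solution of $\Delta H=VH$ which tends to $1$ at
infinity. Then $H/u$ is a multiple of the Green function of $\Delta_g$ with pole
at infinity. The indicial roots of $\Delta-V$ at a smooth boundary are $-p$ and
$q$, so the natural renormalized unknown is
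\[ \kappa=H/v^q .\]
Its boundary value is a multiple of $d\omega/dS$. Introduce the vector fields
\[ b=\nabla v,\qquad y=\frac{v\nabla H}{qH},\qquad
w=y-b=\frac{v\nabla\kappa}{q\kappa},\qquad a=qy+pb, \]
and the weighted divergence
\[ \DD X=\frac v\kappa\div(\kappa X)=v\div X+q\,w\cdot X .\]
Since $\kappa a=u\nabla H-H\nabla u$, we have $\DD a=0$.

There are four steps.

\begin{theorem}\label{th:I}
If $n=3$, then $|y|$ is bounded by an absolute constant.
\end{theorem}

\begin{theorem}\label{th:II}
There is a locally Lipschitz vector field $X$ in $\Omega\setminus\{\infty\}$ such
that
\[ \QQ:=\DD X-\frac q{n-1}\,a\cdot w \]
satisfies, almost everywhere and with $C=C(n)$,
\[ |w|^2+(1-|y|)^2+|w||X|\leq C\QQ,\qquad |y||X|\leq C(1+\QQ). \]
\end{theorem}

This is the key step. It implies that $\kappa^{1-\ep}(a+(n-1)\ep X)$ has
nonnegative divergence for small $\ep$. Theorem \ref{th:smooth} follows by
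integration, and so does the fact that $H$ is rarely much smaller than it is
in a half-space:

\begin{theorem}\label{th:III}
Let $\delta>0$, $M\geq 1$ and $0<r\leq1/M$. Then
\[ \omega\big(\{\xi\in\pa\Omega : H\leq\delta r^q\text{ in }
\Omega\cap B(\xi,Mr)\}\big)\leq C(\delta^\ep+M^{-1}), \]
where $C$ depends only on $\Omega$.
\end{theorem}

\begin{theorem}\label{th:IV}
If $v\leq\Lambda r$ in $\Omega\cap B(\xi,2r)$, then
\[ \omega(\overline B(\xi,Lr))\geq c\,r^p\sup_{\Omega\cap B(\xi,r)}H, \]
where $L$ and $c>0$ depend only on $n$ and $\Lambda$.
\end{theorem}

Since $p+q=n-1$, the last two theorems give the desired lower bound for
$\omega$ at the scales where the hypothesis of Theorem \ref{th:IV} holds. We
conclude by showing that a set of positive measure on which Theorem
\ref{th:main} fails would itself provide enough such scales.

\subsection{Organization of the paper}
Section \ref{sec:back} constructs $\omega$ and approximates it by means of
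smooth domains. Sections \ref{sec:I} and \ref{sec:II} prove Theorems \ref{th:I}
and \ref{th:II}. Section \ref{sec:III} proves Theorems \ref{th:smooth} and
\ref{th:III}, and Section \ref{sec:IV} proves Theorem \ref{th:IV}. Theorems
\ref{th:main} and \ref{th:drop} are obtained in Section \ref{sec:end}.

\section{Background results on the Green function}\label{sec:back}

Since $g$ is smooth at infinity, the number
\[ m=(n-2)|S^{n-1}|\lim_{x\to\infty}|x|^{n-2}u(x) \]
is positive and finite. Comparison with the exterior of $B_1$ gives
$m\leq C(n)$. Comparison with a bounded positive solution of (\ref{eq:LN}) in a
large ball shows that $v$ is bounded on bounded sets. From (\ref{eq:v}),
\begin{equation}\label{eq:power}
\Delta_gv^\theta=-\theta v^\theta\big(q+(p-\theta)|b|^2\big).
\end{equation}
In particular $v^p/m$ is a positive $\Delta_g$-superharmonic function, and it
has the singularity of a fundamental solution at infinity. Hence the minimal
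Green function $G$ of $\Delta_g$ with pole at infinity exists. Since
$u\Delta_gf=v^2(\Delta-V)(uf)$, we have $H=muG\leq1$. We let
\[ d\mu=mG\,d{\rm vol}_g=Hv^{-p-2}dx=\frac\kappa v\,dx .\]

\begin{lemma}\label{lem:mu}
For every $r>0$, $\displaystyle\int_{\{v<r\}}v(1+|b|^2)\,d\mu\leq C(n)mr$.
\end{lemma}
\begin{proof}
Let $z=(v/\rho)^{1/4}$. By (\ref{eq:power}) and concavity, $z/(1+z)$ is
$\Delta_g$-superharmonic, and its Laplacian is at most $-c(1+|b|^2)$ where
$\rho\leq v<2\rho$. As this function lies between $0$ and $1$, the Riesz
decomposition gives $\int_{\{\rho\leq v<2\rho\}}(1+|b|^2)d\mu\leq Cm$. It remains
to sum over $\rho=2^{-i}r$.
\end{proof}

A subscript $j$ will indicate the objects attached to $\Omega_j$ and to its own
metric $g_{\Omega_j}$. We may assume that $S^n\setminus\Omega_j\subset B_1$.

\begin{lemma}\label{lem:omega}
The measure $\omega$ exists, and for $f\in C_c^\infty(\RR^n)$,
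\begin{equation}\label{eq:green}
m\int f\,d\omega=\int_\Omega\Delta_gf\,d\mu .
\end{equation}
Furthermore, $v_j\uparrow v$ and $H_j\uparrow H$, with local convergence of all
derivatives, $m_j\downarrow m$, and $\omega_j\to\omega$ weakly.
\end{lemma}
\begin{proof}
We have $|\Delta_gf|\leq Cv(1+|b|)$, and this is $\mu$-integrable on bounded
sets by Lemma \ref{lem:mu}. The Dirichlet Green functions of $\Delta_g$ in
$\Omega_j$ increase to $G$. Green's formula in $\Omega_j$ and dominated
convergence therefore give the existence of $\omega$, and (\ref{eq:green}).

The statements on $v_j$ and $m_j$ follow from the definition of $g$ and interior
estimates. Since $V_j$ decreases, the maximum principle gives
$H_j\leq H_{j+1}\leq H$, and the limit is $H$ by minimality.

Finally, write (\ref{eq:green}) for $\Omega_j$. The integrands with respect to
$dx$, extended by zero, converge pointwise and have a common compact support.
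Since $d\mu_j\leq r^{-p-2}dx$ on $\{v_j\geq r\}$, Lemma \ref{lem:mu} and the
Cauchy-Schwarz inequality bound the integral of their absolute value over a set
$E$ by $Cr+C(r)|E|^{1/2}$. They are thus equi-integrable, and
$\omega_j\to\omega$.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $\pa\Omega$ be smooth. Then $\kappa$ extends to a positive continuous
function up to $\pa\Omega$, $v|\nabla\kappa|+v^2|\nabla^2\kappa|\to0$ on
$\pa\Omega$, and
\[ m\,d\omega=(n-1)\kappa\,dS .\]
Formula (\ref{eq:green}) holds for every
$f\in C^2(\Omega)\cap C(\overline\Omega)$ which vanishes near infinity, satisfies
$v\nabla f\to0$ on $\pa\Omega$, and has $\Delta_gf$ nonnegative or
$\mu$-integrable.
\end{lemma}
\begin{proof}
By \cite{Ki}, $v$ is of class $C^{2+\alpha}$ up to $\pa\Omega$, where
$|\nabla v|=1$. By (\ref{eq:v}),
\[ v^{-p}(\Delta-V)(v^qz)=v\Delta z+n\nabla v\cdot\nabla z+(n-1)z\Delta v .\]
For large $C$, the functions $v^q(1+Cv)$ and $v^q(1-Cv)$ are therefore a
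sub- and a super-solution near $\pa\Omega$. It follows that $\kappa$ lies between
two positive constants there. It solves
$\div(v^n\nabla\kappa)=O(v^{n-1})$.

Take local coordinates $(x',v)$, and set $v=|x''|$ with $x''\in\RR^{n+1}$. Then
$\kappa$ becomes a bounded solution of a uniformly elliptic equation in
divergence form in an open set of $\RR^{2n}$. The axis $x''=0$ has zero capacity
and is removable. The right-hand side is $O(1/|x''|)$, hence locally in
$L^{n+1/2}$. By the De Giorgi-Nash theorem, $\kappa$ is H\"older continuous.
Scaled interior estimates now give the assertion on its derivatives.

To conclude, integrate the identity
$\div(\kappa v\nabla f-f\kappa a)=\kappa v^{-1}\Delta_gf$ over $\{v>\rho\}$, let
$\rho\to0$, and note that $a\to(n-1)\nabla v$ on $\pa\Omega$.
\end{proof}

\section{A gradient bound and proof of Theorem \ref{th:I}}\label{sec:I}

Here $n=3$, so that $V=\frac34u^4$. By Lemma \ref{lem:omega}, we may assume that
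$\pa\Omega$ is smooth. The normalization $K\subset B_1$ plays no role in this
section. After a translation and a dilation, we must prove that
\[ |\nabla H(0)|\leq CH(0)\quad\text{if }0\in\Omega\text{ and }u(0)=1 .\]
All constants in this section are absolute.

Let a star denote the effect of the inversion $x\mapsto x/|x|^2$. Thus $u^*$ and
$H^*$ are the Kelvin transforms of $u$ and $H$, $V^*=\frac34(u^*)^4$, and
$u^*\sim1/|x|$ at infinity. Let $\phi$ be the function which plays for
$\Omega^*$ the role that $H$ plays for $\Omega$. By Lemma \ref{lem:smooth},
$\phi=O(d^{3/2})$ and $\nabla\phi=O(d^{1/2})$ near $\pa\Omega^*$. We extend
$\phi$ and $H$ by zero.

\subsection{Two integral bounds}
We claim that
\begin{equation}\label{eq:Vphi}
\|V^*\phi\|_{L^{5/4}}+\|V^*\phi\|_{L^1}\leq C .
\end{equation}
Integrate the inequality
$u^*\Delta\phi^{5/4}-\phi^{5/4}\Delta u^*\geq\frac14V^*u^*\phi^{5/4}$ over
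$\Omega^*$. The boundary $\pa\Omega^*$ contributes nothing, and infinity
contributes $4\pi$. This gives the $L^{5/4}$ bound.

Next, let $\Phi(\tau)=4\pi+\int_{\{u^*<\tau\}}V^*u^*$. This is a continuous
increasing function, equal to the flux of $\nabla u^*$ through $\{u^*=\tau\}$
for regular values $\tau$. By the coarea formula,
$\int|\nabla\min(u^*,\tau)|^2\leq\tau\Phi(\tau)$. Extending $\min(u^*,\tau)$ by
$\tau$ outside $\Omega^*$, we obtain from Sobolev's inequality
\[ |\{u^*\geq\tau\}|\leq C(\Phi(\tau)/\tau)^3 .\]
Consequently $\Phi(\tau)\leq4\pi+C\tau^2\Phi(\tau)^3$. As $\Phi(0+)=4\pi$,
continuity shows that $\Phi\leq8\pi$ on $(0,\tau_0]$ for an absolute $\tau_0>0$.
Therefore $\int_{\{u^*<\tau_0\}}V^*\leq C$ and $|\{u^*\geq\tau_0\}|\leq C$.
H\"older's inequality on the latter set completes the proof of (\ref{eq:Vphi}).

\subsection{Good spheres}
The function $1-\phi$ is the Newtonian potential of $V^*\phi$. By
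(\ref{eq:Vphi}) and the Hardy-Littlewood-Sobolev inequality,
$\|1-\phi\|_{L^{15/2}}+\|\nabla\phi\|_{L^{15/7}}\leq C$. Since $15/7>2$, Morrey's
inequality on spheres gives
\[ \frac1R\int_R^{2R}\max_{\pa B_\rho}(1-\phi)\,d\rho\leq CR^{-2/5}. \]
Hence, for $R\geq R_0$, we have $\phi\geq\frac12$ on $\pa B_\rho$ for at least
half of the radii $\rho\in(R,2R)$.

Return to the original variables, and let $\psi(x)=\phi(x/|x|^2)$. Call $r$
\emph{good} if $r\leq1/R_0$ and $\psi\geq\frac12$ on $\pa B_r$. The function
$\psi/|x|$ is annihilated by $\Delta-V$ in $\Omega\setminus\{0\}$, and
$\int|x|^{-2}V\psi=\int V^*\phi\leq C$.

Let $r$ be good, and let $\chi\geq0$ solve $\Delta\chi=V\chi$ in
$\Omega\cap B_r$ and vanish on $\pa\Omega$. Any $x\neq0$ in $B_r$ lies between
two good spheres of radii at most $\min(2|x|,r)$. The maximum principle in this
shell gives $\chi(x)\leq4\psi(x)\sup\chi$. Therefore
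\begin{equation}\label{eq:chi}
\int_{B_r}|x|^{-2}V\chi\,dx\leq C\sup_{B_r}\chi .
\end{equation}

\subsection{End of the proof}
For $r$ good, let $\varpi$ be the restriction to $\pa B_r$ of the harmonic
measure at $0$ of $\Delta-V$ in $\Omega\cap B_r$. It is dominated by normalized
surface measure. Its mass is $\chi(0)$, where $\chi=1$ on $\pa B_r$ and $\chi=0$
on $\pa\Omega$. Green's representation in $B_r$ and (\ref{eq:chi}) give
$\chi(0)\geq1-Cr$. Fix $R\geq R_0$ so that this is at least $\frac12$ for
$r\leq1/R$. Since $H(0)=\int H\,d\varpi$, we then have $H\leq4H(0)$ on at least a
quarter of $\pa B_r$.

Multiply the equation $\Delta\log H^*=V^*-|\nabla\log H^*|^2$ by $\phi^2$ and by
the square of a cutoff function, and integrate. This gives
$\int_{B_{2R}\setminus B_R}\phi^2|\nabla\log H^*|^2\leq C$. There is therefore a
good $r\in(1/(2R),1/R)$ with $\int_{\pa B_r}|\nabla\log H|^2dS\leq C$. By the
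Poincar\'e and Moser-Trudinger inequalities on this two-dimensional sphere, the
mean of $H$ over $\pa B_r$ is at most $CH(0)$. Since $H$ is subharmonic,
$H\leq CH(0)$ in $B_{r/2}$.

Finally, choose a good $r'\in(r/4,r/2)$. Green's representation in $B_{r'}$ and
(\ref{eq:chi}) yield
\[ |\nabla H(0)|\leq C\sup_{B_{r'}}H+C\int_{B_{r'}}|x|^{-2}VH\,dx\leq CH(0). \]
Theorem \ref{th:I} is proved.

\section{Construction of $X$ and proof of Theorem \ref{th:II}}\label{sec:II}

\subsection{A family of vector fields}
Let $t=|y|$ and $s=1-t^2$. Since $\Delta H>0$, we have $t>0$ almost everywhere.
Where $t>0$, set
\[ \nu=y/t,\qquad h=v\div\nu,\qquad k=v\,\pa_\nu\nu,\qquad Z=k-h\nu, \]
and write $w=w_0\nu+w'$ with $w'\perp\nu$. Let $A$ be the restriction of
$v\nabla\nu$ to $\nu^\perp$. It is $v$ times the second fundamental form of the
level set of $H$, so that $|A|^2\geq h^2/(n-1)$.

The symmetric matrix $Y=q^{-1}v^2\nabla^2\log H$ satisfies
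\[ \tr Y=p-qt^2,\qquad v\pa_jy_i=Y_{ij}+y_ib_j .\]
It follows that $tk$ is the component of $Y\nu$ orthogonal to $\nu$, and that
$th=\tr Y-Y\nu\cdot\nu$. Hence
\begin{gather}
t^2Z=Yy-(\tr Y)y,\label{eq:Z}\\
v\nabla t=Y\nu+tb=(ps-th-tw_0)\nu+t(k-w').\label{eq:t}
\end{gather}
We also find $\DD y=p(1-y\cdot b)$ and, by (\ref{eq:v}),
$\DD b=-q(1-y\cdot b)$. Since $1-y\cdot b=s+tw_0$,
\begin{equation}\label{eq:Dw}
\DD w=(n-1)(s+tw_0),\qquad \DD\nu=h+qw_0 .
\end{equation}
The Euclidean identity
$\div(\pa_\nu\nu-\nu\div\nu)=\tr[(\nabla\nu)^2]-(\div\nu)^2$ gives
$v\div Z=|A|^2-h^2+b\cdot Z$. As $b+qw=y+pw$, we obtain
\begin{equation}\label{eq:DZ}
\DD Z=|A|^2-h^2-th-phw_0+p\,k\cdot w'.
\end{equation}
Lastly, $a=(n-1)y-pw$, so that
\begin{equation}\label{eq:aw}
-\frac q{n-1}\,a\cdot w=\lambda|w|^2-qtw_0,\qquad\lambda:=\frac{pq}{n-1}.
\end{equation}

We seek $X$ in the form
\[ X=f(t)Z+F(t)\nu+\zeta(t)w,\qquad f\geq0 .\]
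The product rule and (\ref{eq:t})--(\ref{eq:aw}) give
\begin{equation}\label{eq:Q}
\begin{split}
\QQ={}&f\Big(|A|^2-\frac{h^2}{n-1}\Big)
+\big[tf'|k|^2-\beta\,k\cdot w'+\gamma|w'|^2\big]\\
&+\big[\alpha h^2+\beta hw_0+\gamma w_0^2+c_1h+c_2w_0+c_0\big],
\end{split}
\end{equation}
where
\begin{align*}
\alpha&=tf'-\tfrac{n-2}{n-1}f, & c_1&=F-tF'-tf-psf',\\
\beta&=tf'-pf-t\zeta', & c_2&=qF-tF'-qt+(n-1)t\zeta+ps\zeta',\\
\gamma&=\lambda-t\zeta', & c_0&=s\,(pF'+(n-1)\zeta).
\end{align*}
The first term in (\ref{eq:Q}) is nonnegative.

\subsection{The polynomial field}
If $n\geq5$, or if $t\leq1$, we take
\[ f=t^2,\qquad F=\frac{ts}2,\qquad\zeta=\frac p{n-1}+\frac{\rho s}2, \]
with $\rho=p$ for $n\geq4$, and $\rho=\frac32$ for $n=3$. By (\ref{eq:Z}), this
field is smooth, even where $y=0$. Formula (\ref{eq:Q}) yields
\[ \QQ\geq\lambda|w|^2+t^2\big[2|k|^2-(2-p+\rho)k\cdot w'+\rho|w'|^2\big]
+P(th,tw_0,s), \]
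where $P$ is the quadratic form with constant coefficients
\begin{align*}
P(x_1,x_2,x_3)={}&\frac n{n-1}x_1^2+(2-p+\rho)x_1x_2+\rho x_2^2-2px_1x_3\\
&+\frac{p-2+\rho}2x_2x_3+\frac{3p+(n-1)\rho}2x_3^2 .
\end{align*}
The bracket is positive definite in all cases, because $(2-p+\rho)^2<8\rho$.

If $\rho=p$, the matrix of $P$ is
\[ \begin{pmatrix} \frac n{n-1}&1&-p\\[2pt] 1&p&\frac{p-1}2\\[2pt]
-p&\frac{p-1}2&p(p+2)\end{pmatrix}, \]
and its leading principal minors are
\[ \frac n{n-1},\qquad\frac{np}{n-1}-1,\qquad\frac{q^2(p-1)}{2(n-1)} .\]
Thus $P$ is positive definite for $n\geq5$.

For $n=4$, we have $P=(x_1+x_2)^2+\frac13(x_1-3x_3)^2$. For $n=3$, we have
$\lambda=\frac38$ and
\[ P+\lambda x_2^2=\tfrac{15}8(x_2+\tfrac45x_1)^2
+\tfrac3{10}x_1^2-x_1x_3+\tfrac94x_3^2 .\]
In both cases, $P+\lambda'x_2^2$ is positive definite for some $\lambda'<\lambda$.
This suffices when $t\leq1$, since then $w_0^2\geq(tw_0)^2$.

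Wherever the polynomial field is used, we therefore have
\[ \QQ\geq c\big[(1+t^2)|w|^2+s^2+t^2|Z|^2\big],\qquad
|X|\leq C\big[t^2|Z|+t|s|+(1+t^2)|w|\big]. \]
Since $|1-t|\leq|s|$ and $t^2\leq1+|s|$, the inequalities of Theorem
\ref{th:II} follow.

It remains to define $X$ for $t>1$ when $n=3$ or $4$. The choices below agree
with the previous one at $t=1$, where $f=1$, $F=0$ and $\zeta=p/(n-1)$. The
resulting field is therefore locally Lipschitz, and its derivatives agree with
those of the polynomial field almost everywhere on $\{t\leq1\}$.

\subsection{The case $n=4$, $t>1$}
Take
\[ f=t,\qquad F=t-t^2,\qquad\zeta=\tfrac13-\eta(t-1), \]
with $\eta>0$ small. Let $z=(t^2-1)/t$, so that $t-1\leq z\leq2(t-1)$. Then
\begin{gather*}
\alpha=t/3,\qquad\beta=\eta t,\qquad\gamma=\tfrac23+\eta t,\qquad c_1=tz,\\
|c_2|=\eta(t-1)(2t-1)\leq2\eta tz,\qquad c_0=(2+3\eta)tz(t-1)\geq tz^2 .
\end{gather*}
The form $h^2/3+hz+z^2$ is positive definite, and the cross terms containing $w$
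have coefficients $O(\eta t)$, while $\gamma\geq\eta t$. For a small fixed
$\eta$, we obtain
\[ \QQ\geq ct(|Z|^2+|w|^2+z^2),\qquad|X|\leq Ct(|Z|+|w|+z). \]
In particular $t^3\leq C(1+\QQ)$, and the required inequalities follow.

\subsection{The case $n=3$, $t>1$}
By Theorem \ref{th:I}, $t$ stays in a fixed interval $(1,T]$. Let $z=\sqrt t$,
and take
\[ f=z+\eta(t-1),\qquad F=\frac1{6z}+\frac43z^2-\frac32z^3,\qquad\zeta=\frac14 .\]
Then $tf'\geq\frac12$, and
\begin{gather*}
\alpha=\beta=\frac\eta2(t+1),\qquad\gamma=\frac38,\qquad
c_1=-\frac\eta2(t-1)^2,\\
c_2=\frac{1-z^3}{3z},\qquad c_0=\frac{(z^4-1)(27z+z^{-3}-28)}{24}.
\end{gather*}
Since $z^{-3}\geq1-3(z-1)$, we have $c_0\geq(z^4-1)(z-1)$. Since
$z^3-1\leq3z^2(z-1)$, we have $c_2^2\leq c_0/3$, whereas $4\gamma=\frac32$. Hence
\[ \gamma w_0^2+c_2w_0+c_0\geq c\,(w_0^2+(t-1)^2). \]
The remaining cross terms have coefficients $O(\eta)$, and $\alpha\geq\eta$. For a
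small fixed $\eta$, we obtain
\[ \QQ\geq c\,(|Z|^2+|w|^2+(t-1)^2)\geq c'|X|^2 .\]
Theorem \ref{th:II} is now proved in all dimensions.

\section{Integral estimates and proof of Theorems \ref{th:smooth} and
\ref{th:III}}\label{sec:III}

\subsection{Proof of Theorem \ref{th:smooth}}
Let
\[ W=\frac a{(n-1)\ep}+X .\]
Since $\DD a=0$ and $v\nabla\kappa^{-\ep}=-\ep q\kappa^{-\ep}w$, we have
$\DD(\kappa^{-\ep}W)=\kappa^{-\ep}(\QQ-\ep q\,w\cdot X)$. Theorem \ref{th:II} also
gives
\begin{gather*}
(1-|b|)^2\leq C\QQ,\qquad|b\cdot X|\leq C(1+\QQ),\\
a\cdot b=(n-1)|b|^2+q\,w\cdot b\geq1-C\QQ .
\end{gather*}
We may therefore fix $\ep=\ep(n)\in(0,1)$ so that
\begin{equation}\label{eq:key}
\div(\kappa^{1-\ep}W)\geq\frac{\kappa^{1-\ep}\QQ}{2v},\qquad
b\cdot W\geq1-C\QQ .
\end{equation}

Assume now that $\pa\Omega$ is smooth. In the rest of this subsection, constants
depend only on $n$ and on a lower bound for $m$. Near $\pa B_2$, the function $u$
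is bounded above. It is also bounded below, by Harnack's inequality and the bound
$m\leq C\max_{\pa B_2}u$, which holds because $u$ is subharmonic. Since $H\leq1$,
interior estimates give $\kappa^{1-\ep}|W|\leq C$ on $\pa B_2$.

On $\pa\Omega$, Lemma \ref{lem:smooth} shows that $w\to0$ and $t\to1$, and that
\[ Y+b\otimes b=v\nabla^2v+q^{-1}v^2\nabla^2\log\kappa\to0 .\]
By (\ref{eq:Z}), $Z\to0$. Hence $X\to0$, and $W$ tends to $\ep^{-1}$ times the
inward unit normal. Integration of (\ref{eq:key}) over $\Omega\cap B_2$ gives
\begin{equation}\label{eq:int1}
\frac1\ep\int_{\pa\Omega}\kappa^{1-\ep}dS
+\frac12\int_{\Omega\cap B_2}\kappa^{-\ep}\QQ\,d\mu\leq C .
\end{equation}
Together with Lemma \ref{lem:smooth}, this proves Theorem \ref{th:smooth}.

We also need a version of this bound at a fixed scale. Multiply the first
inequality in (\ref{eq:key}) by the function equal to $0$ for $v\leq r$, to
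$\log_2(v/r)$ for $r<v<2r$, and to $1$ for $v\geq2r$. Integration by parts gives
\[ \int_{B_2\cap\{r<v<2r\}}\kappa^{-\ep}\,b\cdot W\,d\mu\leq C .\]
The second inequality in (\ref{eq:key}), the bound $|b|^2\leq C(1+\QQ)$ and
(\ref{eq:int1}) now yield, for all $r>0$,
\begin{equation}\label{eq:int2}
\int_{B_2\cap\{r<v<2r\}}\kappa^{-\ep}(1+|b|^2)\,d\mu\leq C .
\end{equation}

\subsection{Proof of Theorem \ref{th:III}}
Let $\Omega$ be arbitrary, and let $E$ be the set in the statement. Choose a
smooth function $\varphi$, with $0\leq\varphi\leq1$, equal to $1$ on $E$,
supported in the open $Mr$-neighborhood of $E$, and such that
$|\nabla^i\varphi|\leq C(Mr)^{-i}$ for $i=1,2$. Its support lies in $B_2$. Let
$\chi$ be a fixed smooth function, equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$.

We work in $\Omega_j$, and omit the subscript in the next two formulae. By
(\ref{eq:v}), the function $f=\varphi\,\chi(v/r)$ satisfies
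\[ |\Delta_gf|\leq C(1+|b|^2)\Big(\varphi\,{\bf 1}_{\{r<v<2r\}}
+\frac v{Mr}{\bf 1}_{\{v<2r\}}\Big). \]
Where $\varphi\neq0$ and $v_j>r$, we have $\kappa_j\leq\delta$, because
$H_j\leq H\leq\delta r^q$. Lemmas \ref{lem:smooth} and \ref{lem:mu} therefore give
\begin{equation}\label{eq:phi}
\int\varphi\,d\omega\leq\frac{C\delta^\ep}m
\int_{B_2\cap\{r<v<2r\}}\kappa^{-\ep}(1+|b|^2)\,d\mu+\frac CM .
\end{equation}
Since $m_j\geq m$, estimate (\ref{eq:int2}) holds uniformly in $j$. Letting
$j\to\infty$ and using Lemma \ref{lem:omega}, we obtain Theorem \ref{th:III}.

\section{A comparison argument and proof of Theorem \ref{th:IV}}\label{sec:IV}

The hypothesis is inherited by $\Omega_j$, since $v_j\leq v$, and the conclusion
passes to the limit by Lemma \ref{lem:omega}. We may thus assume that
$\pa\Omega$ is smooth. For $\rho>0$ and $C_1\geq1$, let
\[ z=1-C_1(v/\rho)^{1/4}-|x-\xi|^2/\rho^2 .\]
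Where $z>0$, we have $v<\rho$ and $|x-\xi|<\rho$, hence
\[ \Delta_g(|x-\xi|^2/\rho^2)\leq C(v/\rho)(1+|b|^2). \]
By (\ref{eq:power}), we may fix $C_1=C_1(n)$ so that
$\Delta_gz\geq(v/\rho)^{1/4}$ on $\{z>0\}$.

Take $\rho=Lr$, with $L$ so large that $z\geq\frac12$ in
$\Omega\cap B(\xi,2r)$. The function $f=\max(z,0)^3$ is
$\Delta_g$-subharmonic, at most $1$, and supported in $\overline B(\xi,\rho)$.
Lemma \ref{lem:smooth} gives
\[ m\,\omega(\overline B(\xi,\rho))\geq\frac34\int_{\Omega\cap B(\xi,2r)}
(v/\rho)^{1/4}v^{-p-2}H\,dx\geq c\,r^{-p-2}\int_{\Omega\cap B(\xi,2r)}H\,dx .\]
The extension of $H$ by zero is subharmonic, so the last integral is at least
$cr^n\sup_{\Omega\cap B(\xi,r)}H$. Since $n-p-2=p$ and $m\leq C(n)$, Theorem
\ref{th:IV} follows.

\section{Proof of the main results and concluding remarks}\label{sec:end}

\subsection{Scales at which the hyperbolic radius is small}

\begin{lemma}\label{lem:thick}
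Let $\sigma$ be a probability measure on $K$ such that
$\sigma(B(x,r))\leq C_0r^{n-1}$ for all $x$ and $r$. There are a constant
$c_*>0$, a sequence $r_i\to0$, and sets $E_i\subset K$ with
$\sigma(E_i)\geq c_*$, such that for all $M\geq1$ and $\xi\in E_i$,
\[ v\leq C(n,M)\,r_i\quad\text{in }\Omega\cap B(\xi,2Mr_i). \]
\end{lemma}
\begin{proof}
Let $Q_i(\xi)$ be the dyadic cube of side $2^{-i}$ containing $\xi$. For
$\sigma$-almost every $\xi$, the numbers
\[ \ell_i=\log_2\big(2^{i(n-3/2)}\sigma(Q_i(\xi))\big),\qquad
\ell_i^*=\max_{i'\geq i}\ell_{i'} \]
are finite, and $\ell_i^*\leq C-i/2$. Let $R_i=\{\xi:\ell_i=\ell_i^*\}$.

The difference $\ell_i^*-\ell_{i+1}^*$ vanishes outside $R_i$. On $R_i$, it is at
most $\log_2(\sigma(Q_i)/\sigma(Q_{i+1}))$. The norm of the latter function in
$L^2(\sigma)$ is at most $C(n)$, because a cube has $2^n$ children and
$x\log^2x$ is bounded on $(0,1]$. Summing and integrating, we find
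\[ \frac N2-C\leq\int(\ell_0^*-\ell_N^*)\,d\sigma
\leq C(n)\sum_{i<N}\sigma(R_i)^{1/2}. \]
Thus $\sigma(R_i)\geq2c_*$ for infinitely many $i$, with $c_*=c_*(n)>0$. For
these $i$, let $r_i=2^{-i}$, and let $E_i$ be the part of $K$ covered by the cubes
$Q$ of side $r_i$ with $\sigma(Q\cap R_i)\geq c_*\sigma(Q)>0$. Then
$\sigma(E_i)\geq c_*$.

Fix such a cube $Q$, and rescale so that its side is $1$. The measure
$\sigma'=\sigma|_{Q\cap R_i}/\sigma(Q)$ has mass at least $c_*$. By the
definition of $R_i$, it gives mass at most $\rho^{n-3/2}$ to each dyadic subcube
of side $\rho$. Let $U$ be the convolution of $\sigma'$ with the decaying
fundamental solution of $1-\Delta$. Since $n-\frac32>n-2$, we have $U\leq C(n)$.
Also $\Delta U=U$ in $\Omega$, and $U\geq c(n,M)$ within distance $2M$ of $Q$.
For a small $c=c(n)$, the function $cU$ is a bounded sub-solution of
(\ref{eq:LN}) which tends to zero at infinity. Hence $cU\leq u_{\Omega_j}$ for
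all $j$, so that $cU\leq u_\Omega$. This is the required bound on $v$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
Suppose that $r^{1-n}\omega(B(\xi,r))\to0$ on a set of positive measure. By
Egorov's theorem, the convergence is uniform on a compact set
$E\subset\pa\Omega$ with $\omega(E)>0$. Lemma \ref{lem:thick} applies to
$\sigma=\omega|_E/\omega(E)$.

Fix $\delta$ and $M$ so that the bound in Theorem \ref{th:III} is less than
$c_*\omega(E)$. For every small $r_i$, there is then a point
$\xi_i\in E\cap E_i$ such that
\[ \sup_{\Omega\cap B(\xi_i,Mr_i)}H>\delta r_i^q .\]
Theorem \ref{th:IV}, applied with radius $Mr_i$, gives
\[ \omega(\overline B(\xi_i,LMr_i))\geq c\,r_i^{p+q}=c\,r_i^{n-1}, \]
with $L$ and $c>0$ independent of $i$. This contradicts the uniform convergence
on $E$, and proves the first assertion.

The second follows from the density theorem \cite[Theorem 6.9]{Mat}: for
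$\tau>0$, the set where a finite measure has upper $\beta$-dimensional density
greater than $\tau$ has finite $\beta$-dimensional Hausdorff measure.

\subsection{Proof of Theorem \ref{th:drop}}
Comparison with an inscribed ball gives $v\geq d/2$, so $v$ and $d$ are
comparable near $\pa\Omega$. By Harnack's inequality and interior estimates, $b$,
$y$, $Y$ and $W$ are bounded there, and $\kappa$ varies by a bounded factor on
each ball $B(x,d(x)/2)$.

We claim that, for $d(x)$ small,
\begin{equation}\label{eq:nonflat}
\int_{B(x,d(x)/2)}(1-|b|)^2\geq c\,d(x)^n .
\end{equation}
If not, translate and rescale along a sequence so that $x=0$ and $d(x)=1$. The
functions $v$, extended by zero, are uniformly Lipschitz. A subsequence converges
locally uniformly to a function $v_\infty$, which solves the first equation in
(\ref{eq:v}) where it is positive, and satisfies $|\nabla v_\infty|=1$ in
$B_{1/2}$. In that ball, $v_\infty$ is then harmonic with gradient of constant
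length, hence affine. By analyticity, it is affine in the component of
$\{v_\infty>0\}$ which contains $0$, and this component is a half-space. Since
$v$ and $d$ are comparable, the unit ball centered at a boundary point nearest to
$0$ is eventually $\delta$-flat. This contradiction proves (\ref{eq:nonflat}).

Let $I(r)=\int_{\{v<r\}}\kappa^{-\ep}d\mu$. By (\ref{eq:nonflat}) and a covering
argument, there is a $C_2\geq1$ such that, for small $r$,
\[ I(r)\leq C\int_{\{v<C_2r\}}\kappa^{-\ep}(1-|b|)^2d\mu .\]
The right-hand side is finite, by (\ref{eq:int1}) for $\Omega_j$ and Fatou's
lemma. Test (\ref{eq:key}) against a cutoff function of $v$, equal to $1$ on
$[2\rho,C_2r]$ and supported in $[\rho,2C_2r]$, and let $\rho\to0$. Since $W$ and
$b$ are bounded, we obtain
\[ I(r)\leq C\big(I(2C_2r)-I(r)\big). \]
By iteration, $I(r)\leq Cr^{2\ep\theta}$ for some $\theta\in(0,1)$.

In the present case, $\varphi\,\chi(v/r)$ equals $\varphi$ near $\pa\Omega$, so
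that (\ref{eq:green}) gives (\ref{eq:phi}) directly in $\Omega$. Take
$r^{-\theta}$ for the parameter $\delta$ in (\ref{eq:phi}). Together with Theorem
\ref{th:IV}, this shows that
\[ \omega(\overline B(\xi,LMr))\geq c\,r^{n-1-\theta} \]
for all $\xi$ outside a set of measure at most $C(r^{\ep\theta}+M^{-1})$. Let
$r\to0$ along a sequence, and then let $M\to\infty$. It follows that $\omega$ has
positive upper $(n-1-\theta)$-dimensional density almost everywhere. The density
theorem completes the proof.

\subsection{Concluding remarks}
\begin{itemize}
\item The coefficient $\lambda=n(n-2)/(4(n-1))$ in (\ref{eq:aw}) vanishes for
$n=2$. For $n\geq3$, $\QQ$ controls $|w|^2$, and this is what allows a positive
$\ep$. Because of this margin, no modification of the domain, of the kind used
in \cite{JW,W1}, is needed.
\item The results concern the measure attached to $g_\Omega$. They give no new
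bound for Euclidean harmonic measure, nor do they identify the best $\ep$ in
Theorem \ref{th:smooth}.
\item The second term in (\ref{eq:int1}) is a square function which measures how
far $v$ is from being affine. This suggests that the part of $\omega$ which is
absolutely continuous with respect to $(n-1)$-dimensional measure is carried by
a rectifiable set. We have not proved this.
\end{itemize}

\begin{thebibliography}{99}
\bibitem{ALV} M. Akman, J. Lewis and A. Vogel, $\sigma$-finiteness of elliptic
measures for quasilinear elliptic PDE in space, \emph{Adv. Math.} {\bf 309} (2017).
\bibitem{AM} A. Ancona and M. Marcus, Positive solutions of a class of semilinear
equations with absorption and Schr\"odinger equations, arXiv:1309.2810.
\bibitem{ACF} L. Andersson, P. Chru\'sciel and H. Friedrich, On the regularity of
solutions to the Yamabe equation and the existence of smooth hyperboloidal
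initial data for Einstein's field equations, \emph{Comm. Math. Phys.} {\bf 149} (1992).
\bibitem{Bo} J. Bourgain, On the Hausdorff dimension of harmonic measure in higher
dimension, \emph{Invent. Math.} {\bf 87} (1987).
\bibitem{GM} J. Garnett and D. Marshall, \emph{Harmonic Measure}, Cambridge
University Press, 2005.
\bibitem{GS} B. Gidas and J. Spruck, Global and local behavior of positive
solutions of nonlinear elliptic equations, \emph{Comm. Pure Appl. Math.} {\bf 34} (1981).
\bibitem{HJS} Q. Han, X. Jiang and W. Shen, The Loewner-Nirenberg problem in cones,
arXiv:2012.06799.
\bibitem{HS} Q. Han and W. Shen, The Loewner-Nirenberg problem in singular domains,
arXiv:1511.01146.
\bibitem{JW} P. Jones and T. Wolff, Hausdorff dimension of harmonic measures in the
plane, \emph{Acta Math.} {\bf 161} (1988).
\bibitem{Ki} S. Kichenassamy, Boundary behavior in the Loewner-Nirenberg problem,
\emph{J. Funct. Anal.} {\bf 222} (2005), 98--113.
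\bibitem{La} D. Labutin, Thinness for scalar-negative singular Yamabe metrics,
arXiv:math/0506226.
\bibitem{LNV} J. Lewis, K. Nystr\"om and A. Vogel, On the dimension of $p$-harmonic
measure in space, \emph{J. Eur. Math. Soc.} {\bf 15} (2013).
\bibitem{LVV} J. Lewis, G. Verchota and A. Vogel, Wolff snowflakes,
\emph{Pacific J. Math.} {\bf 218} (2005).
\bibitem{LN} C. Loewner and L. Nirenberg, Partial differential equations invariant
under conformal or projective transformations, in \emph{Contributions to
Analysis}, Academic Press, 1974.
\bibitem{Mak} N. Makarov, On the distortion of boundary sets under conformal
mappings, \emph{Proc. London Math. Soc.} {\bf 51} (1985).
\bibitem{Mar} M. Marcus, Complete classification of the positive solutions of
$-\Delta u+u^q=0$, arXiv:1009.3872.
\bibitem{Mat} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces},
Cambridge University Press, 1995.
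\bibitem{Maz} R. Mazzeo, Regularity for the singular Yamabe problem,
\emph{Indiana Univ. Math. J.} {\bf 40} (1991).
\bibitem{Ob} M. Obata, The conjectures on conformal transformations of Riemannian
manifolds, \emph{J. Differential Geom.} {\bf 6} (1971).
\bibitem{W1} T. Wolff, Plane harmonic measures live on sets of $\sigma$-finite
length, \emph{Ark. Mat.} {\bf 31} (1993).
\bibitem{W2} T. Wolff, Counterexamples with harmonic gradients in $\RR^3$, in
\emph{Essays on Fourier Analysis in Honor of Elias M. Stein}, Princeton
University Press, 1995.
\end{thebibliography}

\end{document}
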